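\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{corol}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{propC}{Proposition C}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{claim}{Claim}
\newtheorem*{question}{Question}

\newcommand{\Rr}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}^3}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbf{C})}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\epsi}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

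\begin{document}

\title{Ricci flow along the leaves and hyperbolisation of measured laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if a compact lamination by negatively curved oriented $3$-manifolds has an ergodic invariant transverse measure, then the spheres at infinity of its leaves carry a unique measurable family of round conformal structures. Hence the lamination is, up to measurable leafwise proper homotopy equivalence, a hyperbolic lamination of finite volume. This is a foliated version of the hyperbolisation theorem. The proof uses Ricci flow with surgery on open manifolds, together with a linear isoperimetric inequality which holds along the flow.
\end{abstract}

\section{Introduction}

By the work of W.~Thurston and G.~Perelman~\cite{Per}, a closed $3$-manifold of negative sectional curvature is hyperbolic. In dimension $2$, the corresponding statement remains true for compact laminations: A.~Candel~\cite{Can} proved that negatively curved leaves can be uniformised simultaneously, and R.~Mu\~niz and A.~Verjovsky~\cite{MV} gave a proof by Ricci flow. One is thus led to ask for a foliated version of the hyperbolisation theorem. As far as we know, this question goes back to M.~Gromov.

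A positive answer is known for homogeneous solenoids. These are inverse limits of finite coverings of one closed manifold~\cite{CH}, to which geometrisation can be applied; see~\cite{Ver,Kap}. On the other hand, the literal analogue of Candel's theorem is false. Consider the weak stable foliation of the suspension of an automorphism of $T^3$ with eigenvalues $0<\alpha<\beta<1<\gamma$. Its leaves are covered by the negatively curved space $(\Rr^3,dt^2+\alpha^{2t}dx^2+\beta^{2t}dy^2)$, which is not quasi-isometric to $\HH$~\cite{Pan}, so there is no continuous leafwise hyperbolic metric. (To our knowledge, obstructions of this kind were pointed out by R.~Schwartz and M.~Kapovich.) This foliation has no invariant transverse measure. We shall prove that as soon as there is such a measure, hyperbolisation holds in the measurable category, at the level of homotopy type.

A \emph{round structure} on a topological $2$-sphere is a homeomorphism from that sphere to $\partial\HH$, up to composition with isometries of $\HH$. It makes the sphere the ideal boundary of a copy $Y$ of $\HH$. Let $L$ be a lamination with negatively curved $3$-dimensional leaves and an invariant transverse measure $\mu$. A \emph{round structure at infinity} on $(L,\mu)$ is a measurable choice, for the universal cover $X$ of almost every leaf, of a round structure on $\partial X$ which is preserved by the deck transformations. It has a \emph{volume}, defined in Section~\ref{sec:def}, which is the total volume of the lamination obtained by replacing each $X$ with the corresponding $Y$.

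\begin{theo}\label{thm:main}
Let $L$ be a compact lamination by oriented $3$-manifolds with a leafwise metric of negative sectional curvature. Let $\mu$ be an ergodic invariant transverse measure. Then $(L,\mu)$ has a round structure at infinity. This structure is unique up to a null set of leaves, and its volume is finite.
\end{theo}

No pinching is assumed, and there is no hypothesis on the topology of the leaves or on the transversals.

\begin{corol}\label{cor:main}
Under the same hypotheses, almost every leaf $X/\Gamma$ is properly homotopy equivalent to a complete hyperbolic $3$-manifold $Y/\Gamma$. These manifolds and equivalences depend measurably on the leaf, and the union of their frame bundles carries a finite $\PSL$-invariant measure.
\end{corol}

We stress that we do not obtain a hyperbolic metric on the leaves of $L$ themselves. This would require deforming the homotopy equivalences into diffeomorphisms, a problem which we leave open. Theorem~\ref{thm:main} is thus analogous to Cannon's conjecture, a proof of which has recently appeared~\cite{Cannon}. The role of the cocompact group is played here by the transverse measure, and we make no use of that work. The uniqueness assertion is a form of Mostow rigidity; for related results see~\cite{BFS,AMV}.

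Our main tool is the Ricci flow with surgery for open manifolds of L.~Bessi\`eres, G.~Besson and S.~Maillot~\cite{BBM1,BBM2}. In their construction, surgery is triggered by a curvature threshold, and the time between surgeries is bounded below without any volume argument. It can therefore be run on all the leaves at once.

Two difficulties arise in the long time analysis. The first is incompressibility. R.~Hamilton's argument~\cite{Ham} follows a fixed loop in a hyperbolic piece which persists forever, and in our setting we do not know that any piece persists. We show instead that, for the normalised flow, areas grow at exponential rate at most $4/7$, whereas the least area $A$ spanning a loop of length $\ell$ satisfies $A'\le -A+2\ell$. Since $4/7<1$, a linear isoperimetric inequality holds on average, uniformly in time. It follows that most of the thick part looks like $\HH$ on large balls.

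The second difficulty is to relate these balls to the initial metric, since we have no uniform control on the distortion between the two. For this we let probability measures evolve by the heat equation, and attach to them a degree which can be lost neither in the thin part nor in the limit. The idea of working with diffused measures and their barycentres is due to Gromov~\cite{Gro} and to Besson, Courtois and Gallot~\cite{BCG}. A limit of nonzero degree then yields the boundary homeomorphism.

In Section~\ref{sec:def} we reduce Theorem~\ref{thm:main} to three statements, Propositions~A, B and~C. Section~\ref{sec:degree} establishes the properties of the degree, and Section~\ref{sec:flow} contains the Ricci flow arguments. The three propositions are proved in Sections~\ref{sec:A}, \ref{sec:B} and~\ref{sec:C}. The last section contains the proof of Corollary~\ref{cor:main} and two questions.

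\section{Couplings and diffusions}\label{sec:def}

\subsection{Definitions}

Let $L,\mu$ be as in Theorem~\ref{thm:main}. As usual, $L$ is metrisable and all leafwise derivatives of the metric are continuous, so the leaves have uniformly bounded geometry. We scale the metric so that the sectional curvatures are at most $-1$. The letter $X$ always denotes the universal cover of a leaf, and $\bar X=X\cup\partial X$. Constants denoted by $C$ may change from line to line. We fix $p>2$ such that $\int_Xe^{-p\,d(x,\cdot)}\le C$ for all $X$ and $x\in X$.

Let $m$ be the product of $\mu$ with the leafwise volume, normalised so that $m(L)=1$. A point of $L$ is a pair $(X,x)$ up to deck transformations. A construction is \emph{invariant} if it is measurable and commutes with deck transformations. Null sets of leaves are discarded without notice. The invariance of $\mu$ gives the \emph{mass transport principle}: for every invariant function $k\ge0$ on $X\times X$,
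\begin{equation}\label{eq:mtp}
\int_L\int_Xk(x,x')\,dx'\,dm(x)=\int_L\int_Xk(x',x)\,dx'\,dm(x).
\end{equation}

A \emph{configuration} consists of a space $X$, an oriented copy $Y$ of $\HH$, and some further measurable data. Configurations are considered up to deck transformations of $X$ and direct isometries of $Y$, and constructions are required to commute with both.

\begin{defi}
A \emph{coupling} is a pair of nonzero $\sigma$-finite measures $\EE_X$, $\EE_Y$, on configurations with a base point in $X$ and with a base frame in $Y$ respectively, such that the projection of $\EE_X$ to $L$ is absolutely continuous with respect to $m$, and
\begin{equation}\label{eq:coupling}
\EE_Z\int_{Z'}k(z,z')\,dz'=\EE_{Z'}\int_Zk(z,z')\,dz
\end{equation}
for all $Z,Z'\in\{X,Y\}$ and all invariant $k\ge0$.
\end{defi}

Integration over $Y$ includes averaging over the frames at each point, so the case $Z=Z'=Y$ says that $\EE_Y$ is $\PSL$-invariant. Suppose that we are only given $\EE_X$, satisfying the case $Z=Z'=X$, and an invariant function $W\ge0$ on $Y\times X$ with $\int_XW(y,x)\,dx=1$. Then
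\begin{equation}\label{eq:EY}
\EE_Yf=\EE_X\int_Yf(y)W(y,x)\,dy
\end{equation}
defines a coupling, which does not depend on $W$.

This applies when $Y$ is given by a round structure on $\partial X$. The visual measure of $y\in Y$ is then an atomless measure on $\partial X$, and has a Busemann barycentre $P(y)\in X$~\cite{BCG}. We take for $W(y,\cdot)$ the normalised indicator function of $B(P(y),1)$. The \emph{volume} of the round structure is $\EE_Y1$.

For $x\in X$ and $\xi\in\bar X$, let $v_x(\xi)\in T_xX$ be the vector of length $\tanh d(x,\xi)$ pointing toward $\xi$. Thus $v_x$ is a homeomorphism from $\bar X$ to the closed unit ball of $T_xX$. By Hessian comparison, the vector fields $x\mapsto v_x(\xi)$ are uniformly Lipschitz. Fix a smooth rotation invariant $3$-form $\varrho\ge0$ on $\Rr^3$, of integral $1$, with support in the open ball $B_{1/2}$ of radius $1/2$.

\begin{defi}
Let $N$ be a complete oriented riemannian $3$-manifold. A \emph{diffusion} is a map $\nu:N\to\Prob(\bar X)$ which is locally Lipschitz for the total variation norm. It is a \emph{$\Lambda$-diffusion} if it is $\Lambda$-Lipschitz. For $x\in X$ we set
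$$b_x(y)=\int v_x\,d\nu_y,\qquad \omega_x=b_x^*\varrho,\qquad
J_x=|{\wedge^2}db_x|\,1_{\{|b_x|<1/2\}},\qquad \tau(x)=\int_NJ_x.$$
\end{defi}

We shall see that if $\nu$ is a $\Lambda$-diffusion and $\tau$ is locally integrable, then $\int_N\omega_x$ is the same integer for almost all $x$. We call it the \emph{degree} of $\nu$.

\subsection{Deduction of Theorem~\ref{thm:main} from Propositions A, B, C}

\begin{propA}
There exist $\Lambda$ and a coupling whose data is a $\Lambda$-diffusion $\nu:Y\to\Prob(\bar X)$, such that $\EE_X(1+\tau)<\infty$ and the degree of $\nu$ is almost surely nonzero.
\end{propA}

\begin{propB}
For any such coupling we have $\EE_Y1<\infty$. Moreover, after adding independent random data to the configurations, there is an invariant homeomorphism $\partial Y\to\partial X$.
\end{propB}

\begin{propC}
Let $\EE_X$ be a finite measure on pointed spaces $(X,x)$ equipped with two round structures on $\partial X$, and assume that it satisfies the mass transport principle. If one of the two structures has finite volume, then they coincide almost surely.
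\end{propC}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions A, B, C]
The round structures on a sphere form a Polish space. Using the maps $v_x$, we see that those on the spheres $\partial X$ form a standard Borel bundle over $L$. Propositions~A and~B provide a finite measure on this bundle which satisfies the mass transport principle, and for which the volume is finite. Its projection to $L$ has a density which is constant along the leaves, hence constant by ergodicity.

Let $\lambda_x$, $x\in L$, be the conditional probability measures on the fibres. By the mass transport principle, $\lambda_x$ is essentially independent of $x$ on almost every $X$. Hence $\int\lambda_x\otimes\lambda_x\,dm(x)$ also satisfies the mass transport principle. By Proposition~C, almost every $\lambda_x$ is a Dirac mass. This gives a round structure at infinity of finite volume, and Proposition~C shows that there is no other.
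\end{proof}

\section{The degree of a diffusion}\label{sec:degree}

Let $\nu$ be a diffusion. Apply Rademacher's theorem to $y\mapsto\int f\,d\nu_y$ for a countable dense set of continuous functions $f$. We find that at almost every $y$ there are weak derivatives $\partial_u\nu$, $u\in T_yN$, which are signed measures of total mass zero.

\begin{lem}\label{lem:thin}
At such a point $y$, for all $u,u'\in T_yN$,
$$\int_{\{x\,:\,|b_x(y)|<1/2\}}|\partial_ub_x\wedge\partial_{u'}b_x|\,dx\le C\,\|\partial_u\nu\|\,\|\partial_{u'}\nu\|.$$
In particular, a $\Lambda$-diffusion satisfies $\int_XJ_x(y)\,dx\le C\Lambda^2$. It also satisfies $|\omega_x|\le C\Lambda J_x$.
\end{lem}

\begin{proof}
If $|b_x(y)|<1/2$, then the set of pairs $(\xi,\xi')$ with $\langle v_x(\xi),v_x(\xi')\rangle<1/2$ has $\nu_y\otimes\nu_y$-measure at least $1/6$. For such a pair, $x$ is at bounded distance from $[\xi\xi']$. Moreover, $\partial_u\nu$ is an integral of measures $\delta_{\xi_1}-\delta_{\xi_2}$ against a positive measure of mass at most $\|\partial_u\nu\|$. By Fubini's theorem it suffices to prove that
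$$\int_{\{d(x,c)\le C\}}\big|(v_x(\xi_1)-v_x(\xi_2))\wedge(v_x(\xi_3)-v_x(\xi_4))\big|\,dx\le C$$
for every complete geodesic $c$ and all $\xi_1,\dots,\xi_4\in\bar X$.

Let $q_i$ be the projection of $\xi_i$ to the closure of $c$, and let $\epsi(x)=\max_ie^{-d(x,q_i)}$. For $x$ near $c$, comparison with $\HH$ shows that each $v_x(\xi_i)$ is within $C\epsi(x)$ of one of the two vectors $v_x(c(\pm\infty))$. Both factors of the wedge product are thus within $C\epsi(x)$ of multiples of one vector. Hence the integrand is at most $C\epsi(x)$, whose integral is bounded.
\end{proof}

We recall some standard consequences of the area formula and Stokes' theorem. Let $\beta:N\to\Rr^3$ be locally Lipschitz and $a$ be a compactly supported Lipschitz function on $N$. Set $n_a(q)=\sum_{\beta(y)=q}a(y)\operatorname{sign}\det d\beta(y)$. Then $n_a$ has bounded variation, and
\begin{equation}\label{eq:bv}
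\int_Na\,\beta^*\varrho=\int n_a\,\varrho,\qquad |Dn_a|\le\beta_*\big(|da|\,|{\wedge^2}d\beta|\vol\big).
\end{equation}
The inequality holds for maps into any oriented riemannian $3$-manifold. If $\beta_s$, $s\in[0,1]$, is a locally Lipschitz homotopy, then
\begin{equation}\label{eq:homotopy}
\Big|\int_Na\,(\beta_1^*\varrho-\beta_0^*\varrho)\Big|\le C\sup|\partial_s\beta|\int_0^1\!\!\int_{\{|\beta_s|<1/2\}}|da|\,|{\wedge^2}d\beta_s|\,ds.
\end{equation}

\begin{lem}\label{lem:degree}
\begin{enumerate}[(i)]
\item Let $\nu$ be a $\Lambda$-diffusion with $\tau$ locally integrable. Then $\int\omega_x$ is almost everywhere equal to a constant integer. If $a$ is bounded and $1$-Lipschitz, then $x\mapsto\int a\,\omega_x$ has a weak gradient of norm at most $C\tau$.
\item Let $\nu^0,\nu^1$ be diffusions and $\nu^s=(1-s)\nu^0+s\nu^1$. If $\omega^0_x$, $\omega^1_x$ and $\int_0^1J^s_x\,ds$ are integrable on $N$, then $\int\omega^0_x=\int\omega^1_x$.
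\item If $F:N\to X$ is proper and continuous, and $b_x-v_x\circ F$ tends to $0$ at infinity, then $\int\omega_x=\deg F$.
\item If $\nu$ is a $\Lambda$-diffusion and $a$ is Lipschitz with compact support $K$, then
$$\Big|\int a\,\omega_x\Big|\le C(\Lambda)\,(\sup|a|+\sup|da|)\Big(\int_KJ_x\Big)^{4/3}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi_j:N\to[0,1]$ be compactly supported, $1$-Lipschitz, and equal to $1$ on the ball of radius $j$ around a fixed point.

(i) If $\tau(x)<\infty$, then the number of preimages under $b_x$ is an integrable function on $B_{1/2}$. Applying~\eqref{eq:bv} to $\chi_j$ and letting $j\to\infty$, we see that the integer-valued function $n_1$ is constant on $B_{1/2}$. Its value is $\int\omega_x$. Next apply~\eqref{eq:homotopy} to $b_x$, read in a parallel frame as $x$ moves along a geodesic. This bounds the gradient of $\int a\chi_j\,\omega_x$ by $C\int|d(a\chi_j)|J_x$. Letting $j\to\infty$ gives the second assertion, and for $a=1$ the constancy.

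(ii) Apply~\eqref{eq:homotopy} to $\chi_j$ and let $j\to\infty$.

(iii) Outside a compact set, the linear homotopy from $b_x$ to $v_x\circ F$ avoids $B_{1/2}$.

(iv) Set $I=\int_KJ_x$. In $B_{1/2}$, the function $n_a$ vanishes outside a set of measure at most $C\Lambda I$. If this is less than half the volume of $B_{1/2}$, then the H\"older and Sobolev inequalities give
$$\int_{B_{1/2}}|n_a|\le C(\Lambda I)^{1/3}\,|Dn_a|(B_{1/2})\le C(\Lambda)\sup|da|\,I^{4/3}.$$
Otherwise $I$ is bounded below, and we use $|\omega_x|\le C\Lambda J_x$.
\end{proof}

On a manifold of bounded geometry, we call \emph{bump measure} at $y$ the probability measure with density proportional to $(1-d(y,\cdot))_+$. It is a Lipschitz function of $y$ for the total variation norm.

\section{Ricci flow along the leaves}\label{sec:flow}

\subsection{Ricci flow with bubbling-off}

Let $g_0$ be a constant multiple of the given metric, so large that it is normalised in the sense of~\cite{BBM2}. If $g(t)$ is a Ricci flow starting from $g_0$, we work with the metrics $g_s=e^{-4s}g(t)$, where $e^{4s}=1+4t$. With $E=\Ric+2g$ and $S=R+6$, we have
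\begin{equation}\label{eq:flow}
\partial_sg=-2E,\qquad\partial_s\vol=-S\vol,\qquad\partial_sS=\Delta S+2|E|^2-4S.
\end{equation}
A subset of spacetime is \emph{unscathed} if no surgery affects it. A \emph{strong $\delta$-neck} is an unscathed region which, after parabolic rescaling, is $\delta$-close to the shrinking round cylinder $S^2\times(-\delta^{-1},\delta^{-1})$ over the time interval $[-1,0]$, with final scalar curvature $1$.

At a given time, let $r(x)$ be the largest $r\le1/2$ such that the sectional curvatures on $B(x,r)$ are at least $-r^{-2}$. This function is $1$-Lipschitz. We say that $x$ is \emph{$w$-thick} if $\vol B(x,r(x))\ge w\,r(x)^3$.

\begin{theo}\label{thm:flow}
For every small $\delta>0$ there are invariant complete metrics $g_s$, $s\ge0$, on the spaces $X$, starting from $g_0$, with the following properties.
\begin{enumerate}[(i)]
\item The geometry is uniformly bounded on compact time intervals, $S\ge0$, and the Hamilton--Ivey pinching estimate holds. Equation~\eqref{eq:flow} holds outside a discrete set of times, at which the metric jumps down. The identity $(X,g_s)\to X$ is a quasi-isometry.
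\item Each jump takes place in a disjoint union of $3$-balls, bounded by the middle spheres of disjoint strong $\delta$-necks whose outer halves meet none of the balls. The new metric on each ball is an almost standard cap at the scale of the neck, and satisfies $R\ge\delta^{-1}e^{4s}$.
\item For $w,D>0$ there are $\rho(w)\in(0,1/2)$, $K(w,D)$ and $s_0(w,D)$ such that the following holds if $x$ is $w$-thick at a time $s\ge s_0$. The set $B_s(x,\rho)\times[s-\rho^2,s]$ is unscathed and satisfies $|\Rm|\le\rho^{-2}$. At each point of $B_s(x,D)$ where $R\ge K$, we have $|\nabla R|\le CR^{3/2}$ and $|\partial_sR|\le CR^2$.
\end{enumerate}
\end{theo}

\begin{proof}
On one leaf, this is the Ricci flow with bubbling-off of~\cite{B3MP}, constructed for open manifolds and their quotients in~\cite[Section 2.1]{BBM2} by the method of~\cite{BBM1}. Assertion~(iii) consists of Perelman's local estimates~\cite[6.3, 6.8, 7.3]{Per}. See~\cite[Theorems 11.1.3 and 11.1.6]{B3MP} for flows with bubbling-off, and~\cite[Section 3]{BBM2} for their validity on open manifolds. Two points remain to be checked.

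First, the construction of~\cite{BBM2} stops if, at a surgery time, the region of high curvature cannot be enclosed in maximal balls bounded by necks. Since $X\cong\Rr^3$, in that case $X$ is exhausted by balls whose boundaries are middle spheres of necks of uniformly bounded diameter. Assume inductively that the identity is a quasi-isometry just before that time. Then each such sphere lies in a $g_0$-ball of bounded radius, and so does the $3$-ball which it bounds. Hence the construction does not stop. Furthermore, the modified balls have bounded diameter and are uniformly separated, so the identity is still a quasi-isometry after surgery.

Second, we need measurability. Between surgeries it follows from the uniqueness of complete flows of bounded curvature and Hamilton's compactness theorem. At a surgery time, one chooses a maximal disjoint family of necks of a prescribed scale. Cover $L$ by finitely many flow boxes, and give the plaques a finite Borel colouring such that necks centred in distinct plaques of the same colour are disjoint~\cite{KST}. Go through the colours in turn, and select measurably in each plaque a parametrised neck centred there and disjoint from the previous ones, whenever there is one. As the necks have definite volume, a bounded number of rounds produces a maximal family. The new metrics on the balls are then also chosen by measurable selection.
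\end{proof}

We fix such a flow, with $\delta$ small enough for the arguments below. The product of $\mu$ with the volume of $g_s$ is a measure $m_s$ on $L$. Its mass $V(s)$ is nonincreasing, and
\begin{equation}\label{eq:volume}
\int_{T-1}^T\int_LS\,dm_s\,ds\le V(T-1)-V(T)\longrightarrow0\quad\text{as }T\to\infty.
\end{equation}

\subsection{A linear isoperimetric inequality}

The first lemma rests on a pinching estimate of the kind used by B.-L.~Chen~\cite{Chen}. What matters here is the value of the constant.

\begin{lem}\label{lem:area}
Let $s\le s'$. From time $s$ to time $s'$, the area element of every tangent plane is multiplied by at most $e^{4(s'-s)/7}$. Consequently, every tangent vector $u$ satisfies
\begin{equation}\label{eq:length}
|u|_s\le e^{4(s'-s)/7}\,\frac{d\vol_s}{d\vol_{s'}}\,|u|_{s'}.
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the principal sectional curvatures. The smallest trace of $\Ric$ on a plane is $\Pi=\lambda_1+\lambda_2+2\lambda_3$, a concave function of the curvature operator. The reaction equations are $\lambda_1'=2(\lambda_1^2+\lambda_2\lambda_3)+4\lambda_1$ and its permutations. They give
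$$\Pi'=2(\Pi^2-3\Pi\lambda_3+4\lambda_3^2)+4\Pi\ge\tfrac78\Pi^2+4\Pi.$$
By the tensor maximum principle for complete flows of bounded curvature~\cite[Chapter 12]{Chow}, the condition $\Pi\ge-32/7$ is preserved between surgeries. It holds initially, since $\Pi\ge-4$. It holds on new caps, where $R$ is large and the Hamilton--Ivey estimate gives $\Pi=R/2+\lambda_3\ge0$. Hence the logarithmic derivative of an area element is at most $-\Pi-4\le4/7$. Surgeries only decrease areas, so the first assertion follows.

Let $a_1^2\ge a_2^2\ge a_3^2$ be the eigenvalues of $g_s$ with respect to $g_{s'}$. We have just seen that $1\le e^{4(s'-s)/7}a_2a_3$. Multiplying by $a_1$ gives~\eqref{eq:length}.
\end{proof}

The next inequality is of a classical type, cf.~\cite[Section 2]{BZ}.

\begin{lem}\label{lem:disc}
A riemannian disc with Gauss curvature $K$ and boundary length $\ell$ satisfies $\int\min(4,-K)\le2\ell$.
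\end{lem}

\begin{proof}
By approximation we may assume that the disc is real analytic. Let $d$ be the distance to the boundary and $\ell(r)$ the length of $\{d=r\}$. The components of $\{d>r\}$ are discs, so the Fiala--Hartman inequality~\cite{Fia,Har} gives $\ell'(r)\le\int_{\{d>r\}}K$ in the sense of distributions. Therefore
$$\int4e^{-2d}=\int_0^\infty4e^{-2r}\ell(r)\,dr\le2\ell+\int(1-e^{-2d})K.$$
It remains to observe that $\min(4,-K)\le4e^{-2d}-(1-e^{-2d})K$.
\end{proof}

Let $\gamma$ be a smooth embedded loop in $X$. Denote by $A_s$, $\ell_s$ and $\kappa_s$ its least spanning disc area, its length and its total curvature for $g_s$. The function $A_s$ is locally Lipschitz between surgeries and does not increase at surgeries. Inequality~\eqref{eq:hamilton} below is Hamilton's~\cite[Section 11]{Ham}.

\begin{lem}\label{lem:ode}
The upper right derivative of $A_s$ satisfies
\begin{align}
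A_s'&\le-A_s+\kappa_s-2\pi,\label{eq:hamilton}\\
A_s'&\le-A_s+2\ell_s.\label{eq:linear}
\end{align}
\end{lem}

\begin{proof}
Since the geometry is bounded, $\gamma$ spans a least area disc, which is conformal and smooth up to the boundary and has finitely many branch points. We have $A_s'\le\int q$, where $q$ is the logarithmic derivative of the area element of this disc. The Gauss equation and $R\ge-6$ give $q\le-1-K$. The Gauss--Bonnet formula, in which branch points have the favourable sign, yields~\eqref{eq:hamilton}.

By Lemma~\ref{lem:area} we also have $q+1\le4$. In the absence of branch points, \eqref{eq:linear} thus follows from Lemma~\ref{lem:disc}. In general, write the induced metric as $h|dz|^2$, and let $K_\epsi$ be the curvature of $(h+\epsi)|dz|^2$. Since $\Delta\log(h+\epsi)\ge\frac{h}{h+\epsi}\Delta\log h$ where $h>0$, we have
$$\min(4,-K_\epsi)\ge(q+1)\,h^2/(h+\epsi)^2.$$
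Apply Lemma~\ref{lem:disc} to the new metric and let $\epsi\to0$.
\end{proof}

\begin{prop}\label{prop:isop}
There are invariant functions $H_s\ge0$ and a constant $C$ independent of $s$ such that $\int_LH_s\,dm_s\le C$ and $A_s\le\int_\gamma H_s\,d\ell_s$ for every $\gamma$.
\end{prop}

\begin{proof}
Since $g_0$ has curvature bounded above by a negative constant, $A_0\le C_0\ell_0$. By~\eqref{eq:linear},
$$A_s\le C_0e^{-s}\ell_0+2\int_0^se^{-(s-\sigma)}\ell_\sigma\,d\sigma.$$
In view of~\eqref{eq:length} we can take
$$H_s=C_0e^{-s/7}\frac{d\vol_0}{d\vol_s}+2\int_0^se^{-(s-\sigma)/7}\frac{d\vol_\sigma}{d\vol_s}\,d\sigma,$$
whose integral is at most $(C_0+14)V(0)$.
\end{proof}

\subsection{The thick part}

\begin{lem}\label{lem:hyp}
Let $s_n\to\infty$, and let $x_n$ be points, in possibly different leaves, which are $w$-thick at time $s_n$ and satisfy $S(x_n,s_n)\to0$. Fix $D,\sigma>0$. Then $B_{s_n}(x_n,D)\times[s_n-\sigma,s_n]$ is unscathed for large $n$, and $E$ tends to $0$ on this set together with all its derivatives.
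\end{lem}

\begin{proof}
We pass to subsequences freely. Consider a smooth limit of connected backward parabolic neighbourhoods of $(x_n,s_n)$. On it, $S$ is nonnegative and vanishes at the base point. By~\eqref{eq:flow} and the strong maximum principle, $S$ and $E$ vanish identically. With Theorem~\ref{thm:flow}(iii) and Shi's estimates, this proves the lemma for $D=\rho/2$ and $\sigma=\rho^2/2$. In particular, $x_n$ is $w'$-thick throughout $I_n=[s_n-\rho^2/2,s_n]$ for some $w'>0$.

Let $D_0$ be the supremum of the radii $D$ such that $E\to0$ on $B_{s_n}(x_n,D)$ at time $s_n$, and suppose that $D_0$ is finite. On each smaller ball, $R$ is eventually negative. Integrate the two derivative estimates of Theorem~\ref{thm:flow}(iii), taken with the radius $2D_0+2$. This bounds $R$, and hence $|\Rm|$ by pinching, on $B_{s_n}(x_n,D_0+c)\times[s_n-c,s_n]$ for some $c>0$. This set is unscathed, because the curvature of new caps tends to infinity. The first paragraph now contradicts the definition of $D_0$. Thus $D_0=\infty$.

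The same applies at any sequence of times in $I_n$. Hence the balls $B_{s_n}(x_n,D)$ are unscathed during $I_n$, and their metrics change by a factor tending to $1$. So $x_n$ is $(w-o(1))$-thick at the beginning of $I_n$, and we can repeat the argument with time steps of fixed length $\rho(w/2)^2/2$.
\end{proof}

We say that $x\in X$ is \emph{$n$-good} at time $T$ if the exponential map of $g_T$ at $x$ embeds the ball of radius $3n$, and the induced metric on this ball is $1/n$-close in $C^2$ to the hyperbolic one.

\begin{prop}\label{prop:good}
For all $w$ and $n$, the $m_T$-measure of the set of points which are $w$-thick but not $n$-good at time $T$ tends to $0$ as $T\to\infty$.
\end{prop}

\begin{proof}
Suppose that $x$ is $w$-thick and $S(x,T)\ge\epsi$. By Theorem~\ref{thm:flow}(iii) and Shi's estimates, the integral of $S$ over $B_T(x,\rho/2)\times[T-1,T]$ is at least $c(w,\epsi)>0$, while $B_T(x,\rho)$ has bounded volume. By~\eqref{eq:mtp} and~\eqref{eq:volume}, the measure of the set of such points tends to $0$.

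If the proposition fails, we therefore find $T_j\to\infty$ and sets $Z_j$ of measure at least $\eta>0$, consisting of $w$-thick points which are not $n$-good, on which $S\to0$ uniformly. By Lemma~\ref{lem:hyp}, for each $D$ and large $j$ we have $\vol B_{T_j}(x,2D)\le C(D)$ for all $x\in Z_j$. For positive integers $D$ and $\sigma\le T_j$, set
$$I_{D,\sigma}(x)=\int_{B_{T_j}(x,D)}H_{T_j-\sigma}\,d\vol_{T_j-\sigma}.$$
By~\eqref{eq:mtp} and Proposition~\ref{prop:isop}, the integral of $I_{D,\sigma}$ over $Z_j$ is at most $C(D)$ for large $j$, independently of $\sigma$. Since $\sum D^{-2}\sigma^{-2}<\infty$, Markov's inequality provides points $x_j\in Z_j$ such that
\begin{equation}\label{eq:markov}
\limsup_jI_{D,\sigma}(x_j)\le C(D,\eta)\,\sigma^2\quad\text{for all }D,\sigma.
\end{equation}

By Lemma~\ref{lem:hyp}, a subsequence of $(X,g_{T_j},x_j)$ converges to a complete hyperbolic manifold. It is not simply connected, because the $x_j$ are not $n$-good. Hence it contains an embedded loop of total curvature less than $\pi$, obtained by perturbing a closed geodesic or a short horocyclic loop. A thin solid torus around this loop is foliated by loops with the same property.

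Transfer this solid torus to $X$, and fix $\sigma$. For large $j$, all these loops have total curvature less than $\pi$ throughout $[T_j-\sigma,T_j]$, by Lemma~\ref{lem:hyp}. Averaging over the solid torus, we deduce from~\eqref{eq:markov} and Proposition~\ref{prop:isop} that one of them satisfies $A_{T_j-\sigma}\le C\sigma^2$, with $C$ independent of $\sigma$. Now~\eqref{eq:hamilton} gives
$$0\le A_{T_j}\le C\sigma^2e^{-\sigma}-\pi(1-e^{-\sigma}),$$
which is absurd for large $\sigma$.
\end{proof}

\subsection{Heat diffusion through surgeries}

\begin{prop}\label{prop:heat}
There is $\Lambda$ such that for every $s$ there exists an invariant $\Lambda$-diffusion $(X,g_s)\to\Prob(\bar X)$. Its degree is $1$.
\end{prop}

\begin{proof}
We start with the bump measures of $g_0$. Between surgeries, we require $u(y,s)=\int f\,d\nu_{y,s}$ to be the bounded solution of $\partial_su=\Delta u$, for each continuous function $f$ on $\bar X$. This defines probability measures. Suppose $|f|\le1$ and set $Q=\frac12|\nabla u|^2+u^2$. Bochner's formula gives $(\partial_s-\Delta)Q=-|\nabla^2u|^2$, so an upper bound $Q\le Q_0$ is preserved. We shall modify $\nu$ at each surgery so as to keep this bound, using the following fact.

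\begin{claim}
There is $c\in(0,1/2)$ such that the following holds for small $\delta$. If $u$ solves the heat equation on the middle half of a strong $\delta$-neck and $|\nabla u|\le1$ there, then at the final time its derivative along the spheres is at most $1-2c$ on the middle quarter.
\end{claim}

Otherwise, rescaling and taking a limit, we get a solution on the shrinking round cylinder with $|\nabla u|\le1$, whose gradient at some point at the final time is a unit vector tangent to $S^2$. The strong maximum principle for $|\nabla u|^2$ shows that $\nabla u$ is parallel. But parallel fields on $S^2\times\Rr$ are tangent to $\Rr$. This proves the claim.

Consider a ball on which surgery is done. Let $(\vartheta,z)\in S^2\times[0,\delta^{-1})$ be the coordinates on the outer half of its neck. Fix $\vartheta_0\in S^2$ and set $l=10\pi/c$. Replace $\nu$ by the constant $\nu_{(\vartheta_0,l)}$ on the ball, and by
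$$(z/l)\,\nu_{(\vartheta,l)}+(1-z/l)\,\nu_{(\vartheta_0,l)}$$
on the collar $0\le z\le l$. For small $\delta$, a collar of an earlier surgery cannot meet the middle half of our strong neck, because the adjacent cap would then lie in the neck, which is unscathed. So the claim applies. On the ball and the collar, the new function $u$ has gradient at most $(1-c)\sqrt{2Q_0}$. Hence $Q\le(1-c)^2Q_0+1\le Q_0$ there, provided that we chose $Q_0\ge1/c$. We can thus take $\Lambda=\sqrt{2Q_0}$.

Join $\nu$ linearly to the diffusion given by the bump measures of $g_s$. By Lemma~\ref{lem:thin}, the mass transport principle and the finiteness of $V(s)$, Lemma~\ref{lem:degree}(ii) applies for almost every $x$. The supports of the bump measures have bounded diameter in $X$, so the degree is $1$ by Lemma~\ref{lem:degree}(iii).
\end{proof}

\section{Proof of Proposition A}\label{sec:A}

Using Proposition~\ref{prop:good}, choose times $T_n$ at which the set of points that are $1/n$-thick but not $n$-good has measure at most $1/n$. Write $N_n=(X,g_{T_n})$, and let $\calg_n\subset N_n$ be the set of $n$-good points. We equip $N_n$ with the diffusion of Proposition~\ref{prop:heat}. Points of $N_n$ are denoted by $y$, and points of $X$ with its original metric by $x$.

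\subsection{The degree is carried by the good points}

On $N_n$ consider the kernel
$$k(y,y')=\frac1{Z(y')}\Big(1-\frac{10\,d(y,y')}{r(y')}\Big)_+,$$
where $Z(y')$ is chosen so that $\int k(y,y')\,dy=1$. Fix $y$, and write $r=r(y)$ and $\upsilon=\vol B(y,r)$. The function $k(y,\cdot)$ is supported in the closed ball of radius $r/9$. By the Bishop--Gromov inequality, it is bounded by $C/\upsilon$ and its gradient by $C/(r\upsilon)$.

Set $\Phi_n(y,x)=\int k(y,\cdot)\,\omega_x$. Since the degree is $1$, we have $\int\Phi_n(y,x)\,dy=1$ for almost every $x$. The quantity $I(x)=\int_{B(y,r)}J_x$ satisfies $I\le C\upsilon$, and $\int_XI\le C\upsilon$ by Lemma~\ref{lem:thin}. Hence Lemma~\ref{lem:degree}(iv) gives
$$\int_X|\Phi_n(y,x)|\,dx\le\frac{C}{r\upsilon}\int_XI^{4/3}\le C\Big(\frac{\upsilon}{r^3}\Big)^{1/3}.$$
The right-hand side is always bounded, and it is at most $Cn^{-1/3}$ if $y$ is not $1/n$-thick. By the mass transport principle,
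\begin{equation}\label{eq:carried}
\int_L\Big|1-\int_{\calg_n}\Phi_n(y,x)\,dy\Big|\,dm(x)\longrightarrow0.
\end{equation}

\subsection{Passing to the limit}

Fix a frame at a point $o\in\HH$. Let $\calz$ be the set of pairs $(x,\nu)$, where $x\in L$ and $\nu:\HH\to\Prob(\bar X)$ is a $2\Lambda$-diffusion, $X$ being the universal cover based at $x$. Identify $\bar X$ with a ball by means of $v_x$, and give $\calz$ the topology of pointwise weak convergence. Then $\calz$ is compact and metrisable. The group $\PSL$ acts continuously on it, and moving the base point within $X$ is a continuous operation too.

Let $k_0$ be the kernel $k$ of $\HH$, and set
\begin{align*}
\Phi(y,x)&=\int k_0(y,\cdot)\,\omega_x,\\
W(y,x)&=\int_{\HH}\int_X|\Phi(y',x')|\,e^{-p\,d(y,y')-p\,d(x,x')}\,dx'dy',\\
j_D(y,x)&=\int_{B(y,D)}\int_XJ_{x'}(y')\,e^{-p\,d(x,x')}\,dx'dy'\qquad(0<D\le\infty).
\end{align*}
Evaluating at $y=o$, we regard these as functions on $\calz$. The minors of uniformly Lipschitz maps are weakly continuous under uniform convergence. Hence $\Phi$ and $W$ are continuous, and $j_D$ is lower semicontinuous. By Lemmas~\ref{lem:thin} and~\ref{lem:degree}(iv), every element of $\calz$ satisfies
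\begin{equation}\label{eq:sum}
\int_X\big(W+j_1+|\Phi|^{3/4}\big)(o,x)\,dx\le C.
\end{equation}
The open set $\calz^*=\{W>0\}$ is invariant under both changes of base point, and contains $\{\Phi\ne0\}$.

Let $e$ be a frame at a point of $\calg_n$. Retract $\HH$ onto the closed ball of radius $n$ around $o$, and map this ball to $N_n$ using normal coordinates at $e$. Composing with the diffusion of $N_n$, we obtain for each $x\in X$ an element of $\calz$. Set
$$\bar\tau_n(x)=\int_X\tau_n(x')\,e^{-p\,d(x,x')}\,dx',$$
where $\tau_n$ is the function $\tau$ of $N_n$. Then $\log\bar\tau_n$ is $p$-Lipschitz, and $\int_L\bar\tau_n\,dm\le C$ by Lemma~\ref{lem:thin}.

For an integer $K$, let $x$ be distributed according to $m$ on $\{\bar\tau_n\le K\}$, and $e$ according to the volume on $\calg_n$. Let $M_n^K$ be the resulting measure on $\calz$, restricted to $\calz^*$. By~\eqref{eq:sum} and the mass transport principle,
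\begin{equation}\label{eq:bound}
\int\big(W+j_1+|\Phi|^{3/4}\big)\,dM_n^K\le C.
\end{equation}
After extraction, $M_n^K$ converges vaguely on $\calz^*$ to a measure $M^K$, for every $K$. These measures increase with $K$. Their limit $M$ satisfies~\eqref{eq:bound}, so it is a Radon measure.

\begin{lem}\label{lem:M}
\begin{enumerate}[(i)]
\item $M$ is $\PSL$-invariant and satisfies the mass transport principle in the variable $x$.
\item $\int\Phi\,dM=1$.
\item We have $0<j_\infty<\infty$ almost everywhere, and the projection of $M$ to $L$ is absolutely continuous with respect to $m$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The group $\PSL$ is generated by the rotations around $o$ and the translations along one geodesic. On the frames of $N_n$, these correspond to rotations and to the frame flow, which preserve the measure induced by $m_{T_n}$. Over $\calg_n$ the correspondence becomes exact as $n\to\infty$, uniformly on compact subsets of $\HH$. Points at bounded distance from $\calg_n$ are uniformly thick, so they belong to $\calg_n$ outside a set whose measure tends to $0$. Finally, by~\eqref{eq:sum}, each frame contributes a bounded mass to a given compact subset of $\calz^*$. It follows that each $M^K$ is invariant.

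Let $f\ge0$ be a continuous, compactly supported function of an element of $\calz^*$ and a second point $x'\in X$, which vanishes when $d(x,x')>D$. By~\eqref{eq:mtp} and the Lipschitz property of $\log\bar\tau_n$,
$$\iint f(x,x')\,dx'\,dM_n^K\le\iint f(x',x)\,dx'\,dM_n^{K'}\quad\text{if }K'\ge Ke^{pD}.$$
Let $n$, $K'$ and $K$ tend to infinity in this order. By symmetry we get equality for $M$.

(ii) On $\calg_n$ the kernels $k$ converge uniformly to $k_0$. By Lemma~\ref{lem:thin} and~\eqref{eq:carried}, we get $\int\Phi\,dM_n^K=m(\bar\tau_n\le K)+o(1)$. The set $\{|\Phi|\ge\epsi\}$ is compact in $\calz^*$, and by~\eqref{eq:bound} its complement contributes at most $C\epsi^{1/4}$ to the integral. Hence $|1-\int\Phi\,dM^K|\le C/K$. Since $\Phi$ is $M$-integrable, we can let $K\to\infty$.

(iii) For fixed $D$ and large $n$ we have $j_D\le2K$ on the support of $M_n^K$. By semicontinuity, $j_\infty\le2K$ almost everywhere for $M^K$. Moreover $j_\infty>0$ on $\calz^*$. If $U\subset L$ is open, then $\int_{\{x\in U\}}j_1\,dM_n^K\le CK\,m(U)$. This passes to the limit, so $j_1$ vanishes $M$-almost everywhere over any $m$-null set. By~(i) the same is true of $j_\infty$, which gives absolute continuity.
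\end{proof}

Since $0<\int_YW\,dy\le Cj_\infty<\infty$, we can define, for functions $f$ which do not depend on the base frame,
$$\EE_Xf=\int f\,\frac{W(o,x)}{\int_YW(y,x)\,dy}\,dM.$$
By Lemma~\ref{lem:M}(i) and the unimodularity of $\PSL$, we have $\EE_X\int_Yf\,dy=\int f\,dM$ for every invariant $f(y,x)\ge0$, and $\EE_X$ satisfies the mass transport principle. As $\int_XW\,dx$ is finite, Formula~\eqref{eq:EY} completes $\EE_X$ to a coupling.

We have $\EE_Xj_\infty=C\int j_1\,dM<\infty$, whence $\EE_X\tau<\infty$. So the degree $\theta$ is defined, and $\EE_X\theta=\int\Phi\,dM=1$. We restrict the coupling to the invariant set $\{\theta\neq0\}$, which has positive measure. There $1\le|\theta|\le C\tau$, so that $\EE_X1<\infty$. This proves Proposition~A.

\section{Proof of Proposition B}\label{sec:B}

\subsection{Integrable maps}

Let $Z,Z'$ be the two spaces $X,Y$ of a coupling, in either order, and assume that $\EE_Z1<\infty$. The maps $v_y$ are defined for $Y$ in the same way as for $X$.

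\begin{defi}
An invariant continuous map $F:Z\to Z'$ is \emph{integrable} if, for each $z$, the set $F(B(z,2))$ lies within distance $C$ of a connected union $\Sigma(z)$ of at most $C$ geodesic segments, where $\Sigma$ is invariant and $\EE_Z\operatorname{length}\Sigma<\infty$.
\end{defi}

Let $F$ be integrable. By~\eqref{eq:coupling},
$$\EE_{Z'}\int_Ze^{-p\,d(z',\Sigma(z))}\,dz\le C\,\EE_Z(1+\operatorname{length}\Sigma)<\infty.$$
So the inner integral is finite for almost every $z'$. This implies that $F$ is proper. Fix such a $z'$, and set $f=v_{z'}\circ F$ and $\osc(z)=\diam f(B(z,2))$. Since $\osc(z)\le Ce^{-d(z',\Sigma(z))}$, we have
\begin{equation}\label{eq:energy}
\int_Z\osc^p<\infty.
\end{equation}
In particular $\diam f(B(z,1))\to0$ as $z\to\infty$.

A sequence $(z_n)$ in $Z$ is \emph{tame} for $F$ if there is $D$ such that $F^{-1}(F(z_n))\subset B(z_n,D)$ for all $n$, and the sets $F(B(z_n,D))$ have bounded diameter. The next lemma is a variant of the Courant--Lebesgue argument, for energies of the kind studied in~\cite{BP}.

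\begin{lem}\label{lem:boundary}
Let $F$ be integrable and of nonzero degree, and suppose that every point of $\partial Z$ is a limit of a tame sequence. Then there is a continuous map $\partial F:\partial Z\to\partial Z'$ such that $F(z_n)\to\partial F(\zeta)$ whenever $(z_n)$ is tame and tends to $\zeta$.
\end{lem}

\begin{proof}
Identify $\bar Z'$ with the closed unit ball by $v_{z'}$. Let $U$ be a convex, relatively open subset of this ball. Each component of $f^{-1}(U)$ is mapped properly to $U\cap Z'$. Call a component \emph{essential} if its degree is nonzero. There are finitely many essential components, since each of them meets the compact preimage of a given point.

Say that $\zeta\in\partial Z$ is \emph{related} to $\xi\in\partial Z'$ if, for every such $U$ containing $\xi$, the point $\zeta$ lies in the closure of an essential component. This relation is closed. Suppose that $(z_n)$ is tame, $z_n\to\zeta$ and $F(z_n)\to\xi\in U$. For large $n$, the ball $B(z_n,D)$ lies in one component of $f^{-1}(U)$. This component contains a whole fibre of $F$, so its degree is $\deg F$. Hence $\zeta$ is related to $\xi$. It only remains to prove that $\zeta$ is related to at most one point, for then the relation is the graph of a continuous map.

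Let $c$ be a ray tending to $\zeta$, and let $\Omega$ be a component of $f^{-1}(U)$ whose closure contains $\zeta$. It suffices to show that the distance from $f(c(j))$ to $U$ tends to $0$ as $j\to\infty$. We may assume that $c(j)\notin\Omega$. Measure angles at $c(j)$ from the direction of $\zeta$. For large $j$, a fixed point of $\Omega$ is seen at an angle greater than $\pi/2$, while some points of $\Omega$ are seen at an angle less than $\pi/4$. Following a path in $\Omega$, we choose measurably for each $\alpha\in[\pi/4,\pi/2]$ a ray $c_\alpha$ from $c(j)$, of angle $\alpha$, which meets $\Omega$. Thus
$$\operatorname{dist}(f(c(j)),U)\le C\int_0^\infty\!\!\int_{\pi/4}^{\pi/2}\diam f(B(c_\alpha(t),1))\,d\alpha\,dt.$$
These rays stay at distance at least $j$ from $c(0)$. For given $t$, the set of $\alpha$ such that $c_\alpha(t)$ lies in a given unit ball has measure at most $Ce^{-t}$, since the curvature is at most $-1$. By H\"older's inequality, the inner integral is at most
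$$C\Big(e^{-t}\int_{Z\setminus B(c(0),j-1)}\osc^p\Big)^{1/p}.$$
We integrate in $t$ and conclude by~\eqref{eq:energy}.
\end{proof}

\subsection{Centres of signed measures}

Let $Z$ be $X$ or $Y$. For a finite signed measure $\mm$ of total mass zero on $Z$, let $\|\mm\|_*$ be the supremum of $\int a\,d\mm$ over all bounded $1$-Lipschitz functions $a$. Let $\mathcal M(Z)$ be the set of finite signed measures $\mm$ of total mass $1$ such that $\|\mm-\delta_z\|_*<\infty$ for some, hence all, $z\in Z$.

\begin{lem}\label{lem:centre}
There is a Borel map $\mathbf c:\mathcal M(Z)\to Z$, commuting with isometries, such that $d(\mathbf c(\mm),\mathbf c(\mm'))\le\|\mm-\mm'\|_*+C$.
\end{lem}

\begin{proof}
We use two facts from~\cite[Propositions 1.3 and 3.1]{Lang}. Let $\Delta(Z)$ be the set of functions $h$ such that $h(z)+h(z')\ge d(z,z')$ for all $z,z'$. First, there is a canonical retraction $\pi$ of $\Delta(Z)$ onto its set of minimal elements, which is $1$-Lipschitz for the sup distance. It is obtained by iterating $h\mapsto(h+h^*)/2$, where $h^*(z)=\sup_{z'}(d(z,z')-h(z'))$. Second, since $Z$ is geodesic and Gromov hyperbolic, each minimal element is within a uniform distance $C$ of some function $d(z,\cdot)$.

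The function $h_\mm(z)=\|\mm-\delta_z\|_*$ belongs to $\Delta(Z)$, and $|h_\mm-h_{\mm'}|\le\|\mm-\mm'\|_*$. We define $\mathbf c(\mm)$ as the circumcentre of the set of points $z$ such that $\sup|\pi(h_\mm)-d(z,\cdot)|<C+1$. This set is nonempty and has diameter at most $2C+2$.
\end{proof}

\subsection{The proof}

Consider a coupling as in Proposition~A, and let $\theta$ be the degree of $\nu$.

\paragraph{Step 1.}\emph{There is a locally Lipschitz integrable map $G:X\to Y$ such that $\EE_X|{\wedge^k}dG|<\infty$ for $k=1,2,3$.}

\medskip
We first check that $\theta^{-1}\omega_x\in\mathcal M(Y)$ for almost every $x$. Suppose that $\tau(x)<\infty$. For some $D$, the points of $B_{1/2}$ which have at most $D$ preimages under $b_x$, all of them in $B(o,D)$, form a set of positive measure. Let $a$ be bounded and $1$-Lipschitz with $a(o)=0$. Then $|n_a|\le D^2$ on this set, and $|Dn_a|(B_{1/2})\le\tau(x)$ by~\eqref{eq:bv} and a cutoff. The Poincar\'e inequality bounds $\int a\,\omega_x$ independently of $a$, as required.

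By compactness of $L$, for small $\epsi$ there are finitely many local transversals $T_1,\dots,T_l$ whose union is $\epsi$-dense in each $X$, and each of which is $10\epsi$-separated in each $X$. Let $(x_i)$ be the family of all their points in $X$. Let $\mm_i$ be the average of $\theta^{-1}\omega_x$ over $B(x_i,1)$. By Lemma~\ref{lem:degree}(i) and the Poincar\'e inequality on balls of $X$, we have $\mm_i\in\mathcal M(Y)$. For the same reason, the points $y_i=\mathbf c(\mm_i)$ satisfy
\begin{equation}\label{eq:edges}
d(y_i,y_j)\le C+C\int_{B(x_i,20)}\tau\qquad\text{if }d(x_i,x_j)\le10.
\end{equation}

Choose parameters $t_1,\dots,t_l\in[2\epsi,3\epsi]$, and set $\phi_i=(t_h-d(\cdot,x_i))_+$ for $x_i\in T_h$. In the hyperboloid model of $Y$, let $\Psi(\phi)$ be the radial projection of $\sum\phi_iy_i$, and put $G(x)=\Psi(\phi(x))$. The convex hull of finitely many points of $Y$ lies within bounded distance of the segments joining them. So $G$ is integrable, by~\eqref{eq:edges} and because $\EE_X(1+\tau)<\infty$.

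For fixed $x$, the numbers $\phi_i(x)$ which can be nonzero depend on distinct parameters. Moreover, $|{\wedge^k}dG|(x)$ is bounded by a constant times the sum of the Jacobians of $\Psi$ with respect to $k$ of the nonzero variables. When only these $k$ variables vary, $\Psi$ is a projective map. It is therefore injective or everywhere degenerate, and its image lies in a geodesic $k$-simplex within the convex hull of the relevant $y_i$. Hyperbolic triangles and tetrahedra have bounded area and volume. Hence the average of $|{\wedge^k}dG|(x)$ over the parameters is bounded for $k=2,3$, and is controlled by~\eqref{eq:edges} for $k=1$. By Fubini's theorem, almost every choice of parameters completes Step~1.

\paragraph{Step 2.}\emph{We have $\deg G=\theta=\pm1$ and $\EE_Y1<\infty$.}

\medskip
Join $\nu\circ G$ linearly to the diffusion given by the bump measures of $X$. Let $a_1\ge a_2\ge a_3$ be the singular values of $dG$ at a point $x'$. In the corresponding directions, all the diffusions of this homotopy have derivatives of norm at most $C(1+a_i)$. By Lemma~\ref{lem:thin}, they satisfy
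$$\int_X(J_x+|\omega_x|)(x')\,dx\le C(1+a_1)(1+a_2)(1+a_3).$$
The right-hand side has finite expectation by Step~1. By the mass transport principle, Lemma~\ref{lem:degree}(ii) applies for almost every $x$. Together with Lemma~\ref{lem:degree}(iii) and the area formula, it gives
$$1=\int_XG^*\omega_x=\theta\,\deg G,$$
where $\omega_x$ is now the form associated with $\nu$. Both factors are integers. In particular $G$ is onto, and the area formula and~\eqref{eq:coupling} give
$$\EE_Y1\le\EE_Y\,\#G^{-1}(y)=\EE_X|{\wedge^3}dG|<\infty.$$

\paragraph{Step 3.}\emph{There is an integrable map $F:Y\to X$ of degree $\theta$.}

\medskip
Fix a closed oriented hyperbolic $3$-manifold with a geodesic triangulation and an ordering of its vertices. Add to the configuration a covering map from $Y$ to this manifold, chosen independently according to Haar measure. This triangulates $Y$ invariantly.

For each vertex $y_i$, let $\mm_i\in\mathcal M(X)$ be $\theta$ times the pullback by $G$ of the normalised volume form of $B(y_i,1)$. Apply~\eqref{eq:bv} to the proper map $G$, and use the Poincar\'e inequality in $Y$. For adjacent vertices we get
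$$\|\mm_i-\mm_j\|_*\le C\int_{G^{-1}(B(y_i,C))}|{\wedge^2}dG|.$$
Set $F(y_i)=\mathbf c(\mm_i)$, and extend $F$ to each simplex by iterated geodesic coning. The image of a simplex lies within bounded distance of the image of its edges. Hence $F$ is integrable, by Step~1 and~\eqref{eq:coupling}.

The images under $F$ of the bump measures of $Y$ form a $C$-diffusion. Its degree is $\deg F$, by~\eqref{eq:energy} and Lemma~\ref{lem:degree}(iii). Since $\EE_Y1<\infty$, Lemmas~\ref{lem:thin} and~\ref{lem:degree}(ii) show that this degree is also $\theta$.

\paragraph{Step 4.}\emph{The boundary homeomorphism.}

\medskip
Let $Z$ be $X$ or $Y$. The geodesic flow preserves the finite measure induced by $\EE_Z$ on unit vectors. By Poincar\'e recurrence, an invariant subset of $Z$ almost surely either has zero volume or accumulates at every point of $\partial Z$.

For integers $D,D'$, let $A^F_{D,D'}$ be the set of $y\in Y$ such that $F^{-1}(F(y))\subset B(y,D)$ and $\diam F(B(y,D))\le D'$. Define $A^G_{D,D'}\subset X$ in the same way. Since $F$ and $G$ are proper, these two countable families cover $Y$ and $X$. So Lemma~\ref{lem:boundary} applies to both maps. The sets
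$$\{y\in A^F_{D,D'}\ :\ F(y)\in A^G_{D,D'},\ d(G(F(y)),y)\le D\}$$
also cover $Y$, so one of them accumulates at every $\zeta\in\partial Y$. If $y_n\to\zeta$ within this set, then $G(F(y_n))$ tends both to $\zeta$ and to $\partial G(\partial F(\zeta))$. Hence $\partial F$ is a continuous injection between $2$-spheres, and therefore a homeomorphism. This proves Proposition~B.

\section{Proof of Proposition C}\label{sec:C}

We follow the proof of Mostow rigidity by Gromov and Thurston~\cite[Chapter 6]{Thu}, which was adapted to measured couplings in~\cite{BFS}.

Let $Y_1,Y_2$ be the hyperbolic spaces defined by the two round structures, oriented compatibly with $\partial X$. Let $\EE_1,\EE_2$ be the measures given by~\eqref{eq:EY} and $V_1,V_2$ the volumes, with $V_1<\infty$. The mass transport principle on $X$ implies that~\eqref{eq:coupling} holds between $Y_1$ and $Y_2$. The identity of $\partial X$ is a homeomorphism $h:\partial Y_1\to\partial Y_2$. Its Douady--Earle extension $\hat h:\bar Y_1\to\bar Y_2$ is invariant, continuous, and smooth in the interior~\cite{DE}. Thus $\hat h:Y_1\to Y_2$ is proper of degree $1$.

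Let $\sigma\subset\HH$ be a compact regular simplex centred at $o$. For an isometry $g:\HH\to Y_1$, let $\epsi(g)=\pm1$ according as $g$ preserves or reverses orientation. Let $\sigma_g$ be the oriented geodesic simplex spanned by the images of the vertices of $\sigma$ under $\hat h\circ g$. Normalise the Haar measure $dg$ so that $g\mapsto g(o)$ sends it to the volume. For every compactly supported $3$-form $\beta$ on $Y_2$ we have
\begin{equation}\label{eq:smear}
\int\epsi(g)\int_{\sigma_g}\beta\,dg=\int\epsi(g)\int_{\hat h(g\sigma)}\beta\,dg=\vol(\sigma)\int_{Y_2}\beta.
\end{equation}
Indeed, since $\hat h$ is continuous at infinity, the geodesic homotopy from $\hat h(g\sigma)$ to $\sigma_g$ meets the support of $\beta$ only for $g$ in a compact set. By Stokes' theorem, the first two expressions differ by integrals over the lateral faces of these homotopies. These cancel, because composing $g$ with the reflection in a face of $\sigma$ fixes that face and changes the sign $\epsi(g)$. The second equality holds because $\deg\hat h=1$.

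Transport the signed volume of $\sigma_g$, weighted by $\epsi(g)$, to the point $g(o)$. By~\eqref{eq:smear} and~\eqref{eq:coupling},
\begin{equation}\label{eq:mostow}
V_2\vol(\sigma)=\EE_1\int_{\{g(o)=y\}}\epsi(g)\vol^{\pm}(\sigma_g)\,dg,
\end{equation}
where the inner integral is an average over a copy of $\mathrm O(3)$. The right-hand side is at most $v_3V_1$, where $v_3$ is the volume of a regular ideal simplex. Letting $\sigma$ grow, we get $V_2\le V_1$. In particular $V_2$ is finite, and $V_1=V_2$ by symmetry.

As $\sigma$ tends to a regular ideal simplex, the vertices of $\sigma_g$ tend to four distinct ideal points. Passing to the limit in~\eqref{eq:mostow} by dominated convergence, we find that almost surely these points span a simplex of volume $v_3$ for almost every $g$, hence for every $g$ by continuity. So $h$ sends regular ideal simplices to regular ideal simplices. Such a homeomorphism is induced by an isometry~\cite[Section 6.3]{Thu}. Thus the two round structures coincide, which proves Proposition~C.

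\section{Consequences and open questions}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $Y$ be the hyperbolic space bounded by $\partial X$ given by Theorem~\ref{thm:main}. The deck group $\Gamma$ acts on $Y$ by isometries. Taking barycentres of visual measures, we obtain invariant continuous maps $Y\to X$ and $X\to Y$, which extend continuously by the identity at infinity. Since $\Gamma$ acts freely and properly on $X$, the first map shows that it does so on $Y$. The geodesic homotopies from the two compositions to the identity are equivariant and proper. They therefore descend to a proper homotopy equivalence between $X/\Gamma$ and $Y/\Gamma$. The required invariant measure on frames is $\EE_Y$.
\end{proof}

The first question asks whether homotopy equivalence can be improved to diffeomorphism, as it can for closed manifolds.

\begin{question}
Under the hypotheses of Theorem~\ref{thm:main}, is there a measurable leafwise metric on $L$ which is complete and hyperbolic on almost every leaf? Does the normalised Ricci flow converge to such a metric?
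\end{question}

Negative curvature was used both for the initial isoperimetric inequality and for the construction of the degree. Without it, one expects a decomposition into pieces.

\begin{question}
Is there a geometric decomposition theorem for measured laminations by aspherical $3$-manifolds?
\end{question}

\end{document}
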